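# Cosets of strongly rational vertex operator algebras are strongly rational

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the commutant of a strongly rational subalgebra in a simple $C_2$-cofinite vertex operator algebra of CFT type is $C_2$-cofinite. This solves the coset rationality problem. The method also covers affine subalgebras at admissible level. We deduce that the diagonal coset in $L_\kappa(\mathfrak g)\otimes L_\ell(\mathfrak g)$ is strongly rational for every simple Lie algebra $\mathfrak g$, every admissible level $\kappa$ and every positive integer $\ell$.

## 1. Introduction

A vertex operator algebra (VOA) is *strongly rational* if it is simple, of CFT type, self-contragredient, $C_2$-cofinite and rational. By a *subalgebra* $U\subset V$ we mean a vertex subalgebra that is a VOA for the inherited grading, with a conformal vector $\omega^U\in V_2$ satisfying $L_1\omega^U=0$. The *coset*
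$$W=\operatorname{Com}(U,V)=\{v\in V: u_{(m)}v=0\text{ for all }u\in U,\ m\ge0\}$$
is then a VOA with conformal vector $\omega-\omega^U$ [GKO, FZ]. The *coset rationality problem* asks whether $W$ is strongly rational when $U$ and $V$ are.

### Previous results

The best general result is due to McRae [M1, Main Theorem 5]. If $U,V$ are strongly rational, $U=\operatorname{Com}(W,V)$, and $W$ is *assumed* to be $C_2$-cofinite, then $W$ is strongly rational. He leaves the $C_2$-cofiniteness of $W$ open.

It was known in two kinds of cases.

* The coset reduces to a finite group orbifold, as for lattice and Ising subalgebras [Mi, CM, CKLR]. Riesen [R] recently treated orbifolds by all finite groups.
* The coset can be identified with a known algebra. The main examples are the diagonal cosets of type ADE with $\ell=1$ [ACL] and the orthosymplectic cosets of [CL]. Creutzig, Genra and Linshaw [CGL] base their study of $L_\kappa(\mathfrak{osp}_{1|2n})$ on such an identification.

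For conformal nets, Longo [Lo] proved that complete rationality passes to subnets of finite index.

### New results

**Theorem A.** *Let $U$ be a strongly rational subalgebra of a simple VOA $V$ of CFT type. If $V$ is $C_2$-cofinite, so is $\operatorname{Com}(U,V)$. If $V$ is strongly rational, so is $\operatorname{Com}(U,V)$.*

**Theorem B.** *Let $\mathfrak g$ be a simple Lie algebra, $\kappa$ an admissible level and $\ell$ a positive integer. Then*
$$\operatorname{Com}\big(L_{\kappa+\ell}(\mathfrak g),\,L_\kappa(\mathfrak g)\otimes L_\ell(\mathfrak g)\big)$$
*is strongly rational.*

Neither unitarity nor a double commutant condition is assumed. By [H2], all these cosets have modular tensor categories of modules. The case $\mathfrak g=\mathfrak{so}_{2n+1}$, $\ell=1$ is the expectation behind [CL, Conjecture 7.1] on principal $\mathcal W$-algebras of $\mathfrak{osp}_{1|2n}$.

Both theorems follow from the next one.

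**Theorem C.** *Let $V$ be a simple VOA of CFT type, $U$ a subalgebra, and $W=\operatorname{Com}(U,V)$. Assume:*

* **(H1)** *$U$ is simple and strongly finitely generated, and $[\omega^U]$ is algebraic over $\mathbb C$ in the Zhu algebra of $U$.*
* **(H2)** *As a $U$-module, $V$ is a direct sum of objects of a semisimple vertex tensor category $\mathcal C$ with finitely many simple objects. These are simple, ordinary, $C_1$-cofinite modules with rational conformal weights.*
* **(H3)** *The space $V\big/\big(C_2(V)+\sum_{u\in U_{>0}}u_{(-1)}V\big)$ is finite-dimensional.*

*Then:*

*(a) $W$ is $C_2$-cofinite.*

*(b) If moreover $V$ is self-contragredient, $\mathcal C$ is rigid, and all grading-restricted generalized $V$-modules of finite length are semisimple, then $W$ is strongly rational.*

### Idea of the proof

Suppose that $\phi\neq0$ is a functional on $W_d$ that kills $C_2(W)$, with $d$ large. Put $k\approx(\log d)^3$. By (H3), $\phi$ is detected by a $k$-point coset correlation function whose insertions have total weight $O(d/k)$. We place the points on a real interval.

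The condition $\phi(C_2(W))=0$ says that a correlation function stays bounded when a group of points in the vacuum channel is sent to infinity. Inserting a bounded number of auxiliary points in a gap of length about $1/k$ lets us split the configuration into two such groups. Harmonic measure near the tip of a slit then shows that the insertion multiplies the size of the correlation function by at least $e^{cd/\sqrt k}$. Doing this $k$ times contradicts an a priori bound $d^{Cd}$.

Partial translations and auxiliary fields also appear in Riesen's orbifold proof [R], where the functions are single-valued and the argument is algebraic. The counting in Lemma 3.1 is inspired by the moderate growth argument of Etingof and Penneys [EP]. Section 4 makes Huang's differential equations [H1] quantitative. Lemma 5.1 is an effective relative of the spanning theorem of [GN].

## 2. Coset correlation functions

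We assume (H1)–(H3) in Sections 2–6. Positive constants $C,c$, and those implied by $O(\cdot)$, depend only on $U\subset V$ and on choices fixed once and for all. They may change from line to line. The *cost* of a finite linear combination is the sum of the absolute values of its coefficients.

We write $\overline X$ for the product of the weight spaces of a module $X$. For a configuration $z$ of $n$ distinct points of $\mathbb C$, let $\operatorname{sep}z$ and $\operatorname{diam}z$ be the least and greatest distances between its points. Put $\delta(z)=\min(1,\operatorname{sep}z)$. Multivalued functions are normalized on the *base region* of real configurations $z_1>\dots>z_n$.

Let $U_i$ be the simple objects of $\mathcal C$, with $U_0=U$. Then
$$V=\bigoplus_iU_i\otimes W_i,\qquad W_0=W,$$
where the $W_i$ are ordinary $W$-modules, possibly zero. All conformal weights of the $U_i$ and $W_i$ are bounded below and lie in $\frac1N\mathbb Z$ for some $N$.

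If $0\ne w\in W$, the vectors $v_{(m)}w$ with $v\in V$ span $V$. Projecting to $\mathbf 1\otimes W$ shows that those with $v\in W$ span $W$. Thus $W$ is simple.

### Ward identities

Let $X_0,\dots,X_n$ be modules for a VOA $A$. Let $f$ be a rational function whose finite poles are among the $z_j$, with Laurent expansions $\sum f^j_m(t-z_j)^m$ at $z_j$ and $\sum f_m^\infty t^m$ at $\infty$. For $v\in A$ put $v[f]=\sum_{j,m}f^j_mv^{[j]}_{(m)}$, where $[j]$ indicates the tensor factor.

A linear map $\Phi:X_1\otimes\dots\otimes X_n\to\overline{X_0}$ satisfies the *Ward identities at $z$* if, for all such $f$ and $v$,
$$\Phi(v[f]x)=\sum_mf^\infty_mv_{(m)}\Phi(x).\tag{2.1}$$
For $f=(t-z_j)^{-m}$ with $m\geq1$, this reads
$$\Phi(v^{[j]}_{(-m)}x)=\sum_{i\ge0}\tbinom{-m}i(-z_j)^iv_{(-m-i)}\Phi(x)-\sum_{l\ne j}\sum_{i\ge0}\tbinom{-m}i(z_l-z_j)^{-m-i}\Phi(v^{[l]}_{(i)}x).\tag{2.2}$$
An example is $\mathbf Y(v_1\otimes\dots\otimes v_n;z)=Y(v_1,z_1)\cdots Y(v_n,z_n)\mathbf 1\in\overline V$. Its components are rational functions of $z$.

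### Conformal blocks of $U$

Fix bases of the spaces $\operatorname{Hom}(U_i\boxtimes U_j,U_l)$. For simple objects $X_1,\dots,X_n$ put $\mathbf X=X_1\boxtimes(X_2\boxtimes\cdots)$. Composites of basis elements form the *tree basis* of $\operatorname{Hom}(\mathbf X,U_l)$, which has at most $C^n$ elements.

Elements of the dual space $\operatorname{Hom}(U_l,\mathbf X)$ are called *channels*, and elements of the dual basis are called *tree channels*. One associativity move or one elementary braiding replaces a tree by a combination of trees of cost at most $C$.

To a tree $T$ with intertwining operators $\mathcal Y_1,\dots,\mathcal Y_{n-1}$ we attach
$$\Psi_T(u;z)=\mathcal Y_1(u_1,z_1)\cdots\mathcal Y_{n-1}(u_{n-1},z_{n-1})e^{z_nL_{-1}}u_n,$$
and we extend linearly in $T$. We use the following standard facts about vertex tensor categories of $C_1$-cofinite modules [H1, HLZ]; see also [Mo].

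* **(B1)** $\Psi_T$ converges for $|z_1|>\dots>|z_n|$ and extends to a multivalued holomorphic function of the configuration. It satisfies the Ward identities and the $L_{-1}$-derivative property. At every point, $T\mapsto\Psi_T(\,\cdot\,;z)$ is injective.
* **(B2)** Analytic continuation along a braid is given by the braiding of $\mathcal C$.
* **(B3)** Let $T=T_0\circ(T_1\boxtimes\dots\boxtimes T_r)$. Place the $s$-th group of points at $t_s+qy^s$, where $t$ and the $y^s$ lie in their base regions. Then for small $q$,
$$\Psi_T=\Psi_{T_0}\big(\Psi_{T_1}(\,\cdot\,;qy^1),\dots,\Psi_{T_r}(\,\cdot\,;qy^r);t\big).$$
The right side, expanded in homogeneous components of the inner vectors, is a convergent Puiseux series in $q$.

**Lemma 2.1.** *Let $X_j=U_{i_j}$ and $\mathbf a=(a_1,\dots,a_n)$, with $a_j\in W_{i_j}$ homogeneous. There are unique multivalued holomorphic functions $\mathbf F_\lambda(\mathbf a;z)\in\overline{W_l}$, linear in the channel $\lambda:U_l\to\mathbf X$, such that*
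$$\mathbf Y\Big(\bigotimes_j(u_j\otimes a_j);z\Big)=\sum_l\sum_{T}\Psi_T(u;z)\otimes\mathbf F_{T^*}(\mathbf a;z).\tag{2.3}$$
*Here $T$ runs over the tree basis and $T^*$ over its dual. The $\mathbf F_\lambda$ satisfy (B2), and they satisfy (B3) for $\lambda=(\lambda_1\boxtimes\dots\boxtimes\lambda_r)\circ\lambda_0$.*

*Proof.* Up to powers of $z$, the matrix elements of $Y$ with respect to the $W$-factors are $U$-intertwining operators. Hence $Y(u\otimes a,z)=\sum_\mu\mathcal Y_\mu(u,z)\otimes\mathcal Y^\mu(a,z)$, where $\mu$ runs over our bases. Multiplying gives (2.3) as an identity of formal Puiseux series in the ratios $z_{j+1}/z_j$.

Pair this identity with a homogeneous functional on $W_l$. The determinants expressing linear dependence of the left side on the $\Psi_T$ vanish as series, hence as analytic functions. By (B1) and Cramer's rule, there are unique holomorphic coefficients $\mathbf F_{T^*}$.

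Property (B2) follows from uniqueness, because $\mathbf Y$ is single-valued and symmetric. For (B3), expand $\mathbf Y$ by associativity and apply (2.3) to the inner and outer products. The formal composite of the $\mathbf F$'s then solves the linear system (2.3) over the field of Puiseux series in $q$. This system has convergent coefficients and a unique solution. So the composite converges to $\mathbf F_\lambda$. ∎

Uniqueness also gives the following properties, where $\operatorname{wt}\mathbf a=\sum\operatorname{wt}a_j$.

* $\mathbf F_\lambda$ satisfies the Ward identities for $W$.
* Its component of weight $h$ is homogeneous in $z$ of degree $h-\operatorname{wt}\mathbf a$.
* Translating all points by $t$ applies $e^{tL_{-1}}$.
* An insertion of $\mathbf 1\in W$ may be deleted.

## 3. Cutting a channel

Call a channel $\xi:U\to\mathbf X$ *null* if $\mathbf F_\xi(\mathbf a;z)=0$ for all $\mathbf a$ and $z$. By (B2) and (B3), a null channel stays null when it is braided, tensored with another channel out of $U$, or followed by a tensor product of channels.

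Fix simple objects $P,Q$ and a non-null channel $\iota:U\to P\boxtimes Q$. Call a channel $U\to P\boxtimes\dots\boxtimes Q$ *split* if it is obtained from a channel $\iota\boxtimes\Delta'$ by a braid involving neither the first nor the last factor.

**Lemma 3.1.** *There are a channel $\Delta:U\to Z_1\boxtimes\dots\boxtimes Z_r$, a list $\mathbf p$ of homogeneous vectors, and a configuration $y^0$ in the base region with all $|y_j^0|<\frac12$, such that:*

*(a) the weight zero component of $\mathbf F_\Delta(\mathbf p;y^0)$ is $\mathbf 1$;*

*(b) $(1_P\boxtimes\Delta\boxtimes1_Q)\circ\iota$ is a sum of split channels and a null channel.*

*Proof.* Let $r_m$ be the dimension of $\operatorname{Hom}(U,Q^{\boxtimes m}\boxtimes P^{\boxtimes m})$ modulo null channels. It does not depend on the order of the factors. Since $r_1\ge1$ and $r_m\le C^m$, there is an $m\ge2$ with $r_m<mr_{m-1}$.

Let $\sigma_j$ braid the factors $j$ and $j+1$. For $1\le j\le m$ consider the map
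$$\Delta\longmapsto\sigma_j\cdots\sigma_2(\iota\boxtimes\Delta),\qquad\Delta:U\to Q^{\boxtimes(m-1)}\boxtimes P^{\boxtimes(m-1)},$$
where the braid is empty for $j=1$. These $m$ maps preserve null channels and have the same target. Since $r_m<mr_{m-1}$, there is a relation
$$\sum_{j\le l}\sigma_j\cdots\sigma_2(\iota\boxtimes\Delta_j)\equiv0$$
modulo null channels, in which $\Delta:=\Delta_l$ is not null.

Apply $\sigma_{2m-1}\cdots\sigma_{l+1}$. By naturality of the braiding, the term $j=l$ becomes $(1\boxtimes\Delta\boxtimes1)\iota$. For $j<l$, the new braid commutes with $\sigma_j\cdots\sigma_2$ and acts only on the factors of $\Delta_j$. These terms are therefore split. This proves (b).

Let $\mathcal I\ne0$ be the span of all homogeneous components of all $\mathbf F_\Delta(\mathbf p;y)$. By (2.1), $\mathcal I$ is stable under $w_{(m)}$ for $w\in W$ and $m\ge0$.

Take a homogeneous $0\ne x\in\mathcal I$. If its weight is positive, simplicity writes $\mathbf 1$ as a sum of vectors $w_{(m)}x$ of weight zero, and this forces $m\ge0$. So in either case $\mathbf 1\in\mathcal I$. Analyticity, homogeneity and rescaling $\mathbf p$ give (a). ∎

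We fix these data for each of the finitely many non-null tree channels $\iota$. We call the resulting lists $\mathbf p$ the *auxiliary lists*.

## 4. Estimates

### Words

We consider the modules $X=U_i$ over $A=U$, and the module $X=V$ over $A=V$. By (H1) and (H3), there are finite sets $\mathcal G_U\subset\mathcal G_V$ of homogeneous strong generators of positive weight. The *level* $|x|$ of a homogeneous vector is its weight minus the lowest weight of $X$.

For $U_i$, the *base vectors* are a fixed homogeneous basis of the part of weight at most $w_0$, including $\mathbf 1$ if $i=0$. Here $w_0$ is a large constant. For $V$, the only base vector is $\mathbf 1$.

A *word* is an expression
$$x=g^1_{(m_1)}\cdots g^r_{(m_r)}b,$$
with $g^j\in\mathcal G_A$ and $b$ a base vector. A letter $g_{(m)}$ is a *creation letter* if $m<0$, and an *annihilation letter* otherwise. A *monomial* is a word with only creation letters.

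By $C_1$-cofiniteness, the monomials span $X$ when $w_0$ is large. Let $\|x\|$ be the least cost of expressing a vector $x$ through monomials.

The *degree* of a word is $\deg x=|b|+\sum\operatorname{wt}g^j$. Monomials satisfy $\deg x\le|x|$. The *height* $\operatorname{ht}x$ is the largest level of a right subword. We discard words having a right subword of negative level, since they are zero. The *size* of $x$ is $2+\operatorname{ht}x+C_0\deg x$, for a large constant $C_0$.

A mode of a monomial $g^1_{(-l_1)}\cdots g^r_{(-l_r)}\mathbf 1$ is a sum of normally ordered products of modes $g^j_{(m_j)}$, with coefficients $\prod_j\binom{-m_j-1}{l_j-1}$. Hence:

> **(N)** If a mode of a fixed monomial of $A$ acts between levels at most $s$, it is a combination of cost at most $(s+2)^C$ of products of letters with the same generators. All intermediate levels are at most $s+C$.

**Lemma 4.1.** *Consider either a word of size $s$ containing an annihilation letter, or the difference between a monomial of size $s$ and a rearrangement of it. This vector is a combination of cost at most $s^C$ of words of the same level, smaller degree, and size at most $s$. Up to order, each new word retains all but at most two of the original letters. Consequently, every word $x$ of size $s$ satisfies $\|x\|\le s^{C\deg x}$.*

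*Proof.* Use $[g_{(m)},g'_{(m')}]=\sum_{j\geq0}\binom mj(g_{(j)}g')_{(m+m'-j)}$. Each $g_{(j)}g'$ is a fixed combination of monomials of degree less than $\operatorname{wt}g+\operatorname{wt}g'$, so (N) applies.

In the first case, commute the rightmost annihilation letter to the right end. The remaining vector $g_{(m)}b$ is a fixed combination of monomials of degree less than $\operatorname{wt}g+|b|$. In the second case, use at most $s^2$ adjacent transpositions.

Creation letters raise the level, so each new word has height at most $\operatorname{ht}x+C$. Its degree is smaller, so its size has not increased if $C_0$ is large. The last assertion follows by iteration. ∎

Levels and degrees of tensor products are defined additively.

**Lemma 4.2.** *Let $\Phi:X_1\otimes\dots\otimes X_n\to\overline A$ satisfy the Ward identities at $z$, and let $\psi\in A_d^*$. Assume that $d=0$ or that all $|z_j|\le1$. If $x$ is a tensor product of monomials and $D\ge2+n+d+|x|$, then*
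$$|\psi\Phi(x)|\le\max_{R,b}\big(D^{C_1}/\delta(z)\big)^{|x|-|b|}\,|\psi(R\,\Phi(b))|.$$
*Here $C_1$ is a constant, $b$ runs over tensor products of base vectors, and $R$ runs over products of creation letters of total degree at most $|x|$. If $d=0$, only $R=1$ contributes.*

*Proof.* Write $\delta=\delta(z)$. We rewrite expressions $\psi(R\Phi(x'))$, starting from $R=1$ and $x'=x$. If a factor of $x'$ has an annihilation letter, apply Lemma 4.1 to it. Otherwise apply (2.2) to the leftmost letter of some factor. Every step lowers $\deg x'$, and all sizes stay $O(D)$.

A step of the first kind preserves the level and has cost at most $D^C$. A step of the second kind has at most $D^C$ nonzero terms.

* In the first sum of (2.2), only $m+i\le d$ contributes. The coefficient is at most $D^m$, and $|x'|$ drops by at least $m$.
* In the second sum, the coefficient is at most $(2/\delta)^{m+i}$, and $|x'|$ drops by $m+i$.

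Put $K=\max_{R,b}(\delta/D^{C_1})^{|b|}|\psi(R\Phi(b))|$. For $C_1$ large, induction on the degree gives
$$|\psi(R\Phi(x'))|\le K\,(D/\delta)^{|x'|}D^{(C_1-1)\deg x'}$$
for all expressions that arise. Finally use $\deg x\le|x|$. ∎

### Bounds uniform in the number of points

Let $\mathbf 1'$ be the functional on $\overline U$ that takes the coefficient of $\mathbf 1$. For $T\in\operatorname{Hom}(\mathbf X,U)$ put
$$\beta_T(u;z)=\langle\mathbf 1',\Psi_T(u;z)\rangle,\qquad\nu(T,z)=\max_b|\beta_T(b;z)|,$$
where $b$ runs over tensor products of base vectors. Let $\|T\|$ be the largest absolute value of a coordinate of $T$ in the tree basis.

**Lemma 4.3.** *Let $n\geq2$. Under continuation along a path from $z$ to $z'$, the number $\nu(T,\cdot)$ changes by a factor of at most*
$$\exp\left(n^C\Big(1+\log\frac1{\delta(z)\delta(z')}+\int\frac{\max_j|dz_j|}{\delta}\Big)\right).$$

*Proof.* We have $|b|=O(n)$ and $\partial_j\beta_T(b;z)=\beta_T(L^{[j]}_{-1}b;z)$. Apply Lemma 4.2 with $d=0$ and $D=O(n)$. Since $\delta$ is $2$-Lipschitz, the function
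$$\tilde\nu=\max_b(\delta/D^{C_1})^{|b|}|\beta_T(b;z)|$$
satisfies $|d\tilde\nu|\le n^C\tilde\nu\max_j|dz_j|/\delta$ along the path. Apply Gronwall's inequality, and compare $\tilde\nu$ with $\nu$ at the endpoints. ∎

**Proposition 4.4.** *Let $n\geq2$ and $T\ne0$. For $z$ in the base region with all $|z_j|\le n$,*
$$\big|\log\nu(T,z)-\log\|T\|\big|\le n^C\log(2/\delta(z)).$$

*Proof.* We first bound the coefficients of a fixed intertwining operator $\mathcal Y$ among the $U_i$. Let $[u\otimes u']_w$ be the component of weight $w$ of $\mathcal Y(u,1)u'$. We claim that for fixed $x$ and large $w$,
$$\|[x]_w\|\le w^{Cw}.\tag{4.1}$$

Let $E$ be the span of the tensors of level at most $e$. Take $e$ so large that $x\in E$ and every tensor product of monomials of level $e+1$ contains a letter. For homogeneous $x\in E$,
$$(w-\operatorname{wt}x)[x]_w=[L_{-1}^{[1]}x]_w.$$
If $L_{-1}^{[1]}x\notin E$, expand it in monomials and apply (2.2) once, at $z=(1,0)$.

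This yields an operator $S\in\operatorname{End}E$, independent of $w$, such that $[(w-S)x]_w$ is a combination of cost at most $w^C$ of vectors $g_{(-m)}[x']_{w'}$. Here $m\geq1$, $w'<w$, and $x'$ lies in a fixed basis of $E$. Inverting $w-S$ for large $w$ proves (4.1) by induction.

By Lemma 4.3 along a straight path, it suffices to treat $z^\circ=(n-1,\dots,1,0)$. Write $T=\sum_\mu T_\mu\circ(1\boxtimes\mu)$, where $\mu$ runs over the basis morphisms out of $X_{n-1}\boxtimes X_n$. Then $\|T\|=\max_\mu\|T_\mu\|$. Put
$$z(q)=(n-1,\dots,2,q,0),\qquad z'=(n-1,\dots,2,0),$$
$$\nu_0=\nu(T,z^\circ),\qquad\nu_1=\max_\mu\nu(T_\mu,z').$$
For one point, $\nu(T,z)=\|T\|$. By induction and Lemma 4.3, it is therefore enough to show that $\nu_0$ and $\nu_1$ agree up to a factor $e^{n^C}$.

By (B3), for $0<|q|<2$,
$$\beta_T(b\otimes x;z(q))=\sum_{w}\sum_\mu\beta_{T_\mu}(b\otimes[x]^\mu_w;z')\,q^{w-\operatorname{wt}x}.\tag{4.2}$$
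Lemma 4.3 gives a large number $L=n^C$ with two properties. First, $\nu(T,z(q))\le e^L\nu_0$ on $N$ turns of the unit circle. Second, $\nu_0\le e^L\nu(T,z(1/e))$.

The canonical intertwining operator into $X_{n-1}\boxtimes X_n$ is surjective. So each base vector of each summand is a fixed finite sum of vectors $\bigoplus_\mu[x]^\mu_w$. Cauchy's formula for (4.2) and Lemma 4.2 now give $\nu_1\le e^{n^C}\nu_0$.

Conversely, let $x$ be a tensor product of base vectors and take $q=1/e$. By Cauchy's estimate, the terms of (4.2) with exponent above $3L$ contribute at most $Ce^{-2L}\nu_0$. By (4.1) and Lemma 4.2, the other terms contribute at most $e^{n^C}\nu_1$. Thus
$$\nu_0\le Ce^{-L}\nu_0+e^{n^C}\nu_1,$$
and the first term on the right can be absorbed. ∎

## 5. Detecting a functional with few points

Suppose that $d$ is large and that $0\ne\phi\in W_d^*$ kills $C_2(W)\cap W_d$. Extend $\phi$ by zero on the other weight spaces. Then extend it to $V$ as $\mathbf 1'\otimes\phi$ on $U\otimes W$ and zero on the other summands. Thus
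$$\phi(g_{(-m)}V)=0\qquad(g\in\mathcal G_U,\ m\ge1).\tag{5.1}$$
Set
$$k=\lceil(\log d)^3\rceil,\qquad H=d/k.$$
Every fixed power of $k$ is $o(H)$. No constant below depends on $d$ or $\phi$.

**Lemma 5.1.** *After rescaling $\phi$, there is a monomial $x_0\in V_d$ with $\deg x_0=O(H)$ and $\phi(x_0)=1$, and every monomial $x$ satisfies*
$$|\phi(x)|\le d^{Ck\deg x}.$$

*Proof.* Call $g_{(-m)}$ *low* if $1\le m\le k$, and *high* if $m>k$.

By (N) and Lemma 4.1, $C_2(V)\cap V_w$ is contained in the span of the monomials of degree less than $w$. So (H3) gives an $N_0$ with the following property. For each $g\in\mathcal G_V$, the vector $g_{(-1)}^{N_0}\mathbf 1$ is a combination of monomials that have smaller degree or contain a letter from $\mathcal G_U$. Applying $L_{-1}^m/m!$ gives the same conclusion, with cost at most $(m+2)^C$, for
$$\sum_{j_1+\dots+j_{N_0}=m}g_{(-1-j_1)}\cdots g_{(-1-j_{N_0})}\mathbf 1.\tag{5.2}$$

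Consider a product of $N_0k$ low letters with the same generator $g$, and treat the letters as commuting for the moment. For $\zeta^k=1$ put $y_\zeta=\sum_{j=0}^{k-1}\zeta^jg_{(-1-j)}$. Each low letter is a combination of cost one of the $y_\zeta$. In a product of $N_0k$ elements $y_\zeta$, some $y_\zeta$ occurs at least $N_0$ times. Moreover, $y_\zeta^{N_0}$ differs from $(\sum_{j\ge0}\zeta^jg_{(-1-j)})^{N_0}$ by terms containing a high letter.

Now take homogeneous components, use (5.2), and restore the commutators by Lemma 4.1. We find that our product, applied to $\mathbf 1$, is a combination of cost at most $k^{Ck}$ of:

1. monomials of the same degree containing a high letter;
2. monomials of the same degree containing a letter from $\mathcal G_U$;
3. words of smaller degree.

Call a monomial of weight $d$ *reduced* if it has fewer than $N_0k$ low letters for each generator. It has at most $d/k$ high letters, so its degree is $O(H)$. For any word put
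$$\mu(x)=3\deg x-\#\{\text{high letters of }x\}\ge0.$$
Both moves of Lemma 4.1 lower $\mu$.

In a monomial that is not reduced, move $N_0k$ low letters with the same generator to the right end and apply the relation above. Terms of types 1 and 3 have smaller $\mu$. In a term of type 2, move the letter from $\mathcal G_U$ to the left end. By (5.1), only the commutator terms survive under $\phi$, and they have smaller $\mu$.

All sizes stay $O(d)$, so each step has cost at most $d^{Ck}$. Hence, modulo $\ker\phi$, any monomial $x$ of weight $d$ is a combination of reduced monomials of cost at most $d^{Ck\deg x}$. Take for $x_0$ a reduced monomial that maximizes $|\phi|$, and rescale. ∎

**Lemma 5.2.** *Let $x\in V$ be a monomial and $h=|x|+2$. Then $x$ is a combination of cost at most $h^{Ch}$ of vectors $u\otimes a\in U_i\otimes W_i$ with the following properties. The vector $u$ is a monomial of level $O(h)$. The vector $a$ is homogeneous, and for every base vector $b$ of $U_i$,*
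$$|b\otimes a|=O(h),\qquad\|b\otimes a\|\le h^{Ch}.$$

*Proof.* For homogeneous $u\in U$, let $u_m$ be the mode that lowers weights by $m$, and put $o(u)=u_0$. For Zhu's products, the Borcherds identity gives
$$o(u*v)=o(u)o(v)+\sum_{m\ge1}(u_{-m}v_m+v_{-m}u_m),$$
$$o(u\circ v)=\sum_{m\ge1}m(u_{-m}v_m-v_{-m}u_m).$$
By (H1), there is therefore an identity
$$\chi(L_0^U)=\sum_\alpha\sum_{m\ge1}\chi_\alpha(m,L_0^U)\,u^\alpha_{-m}v^\alpha_m,\tag{5.3}$$
with finitely many $\alpha$ and with polynomials $\chi\ne0$ and $\chi_\alpha$. We may assume that $w_0$ exceeds the absolute values of the roots of $\chi$.

Decompose $x=\sum_wx_w$ into $O(h)$ eigenvectors of $L_0^U$. The eigenvalues on $V_{|x|}$ lie in $\frac1N\mathbb Z\cap[-C,h+C]$. By Lagrange interpolation, $x_w$ is obtained from $x$ by a polynomial in $L_0^U$ of degree $O(h)$ and cost at most $h^{Ch}$.

Iterating (5.3) writes $x_w$ as a combination of cost at most $h^{Ch}$ of vectors $SS'x_w$. Here $S$ and $S'$ are products of $O(h)$ modes $u^\alpha_{-m}$ and $v^\alpha_m$ respectively, and $S'x_w$ has $L_0^U$-weight at most $w_0$. Expand
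$$S'x_w=\sum_{b'}b'\otimes a_{b'}$$
over the base vectors $b'$ of all the $U_i$. Then $SS'x_w=\sum_{b'}Sb'\otimes a_{b'}$.

The $U_i$ are simple and pairwise non-isomorphic. Let $b,b'$ be base vectors of the same $U_i$. The density theorem gives a fixed combination $T_{bb'}$ of products of $U$-modes that sends $b'$ to $b$ and kills all other base vectors of all the $U_j$. Hence $b\otimes a_{b'}=T_{bb'}S'x_w$.

Both this vector and $Sb'$ are built from $O(h)$ modes of fixed vectors, with intermediate levels $O(h)$. By (N) and Lemma 4.1, both have norm at most $h^{Ch}$. Expanding $Sb'$ in monomials finishes the proof. ∎

For a channel $\lambda:U\to\mathbf X$, put $F_\lambda=\phi\circ\mathbf F_\lambda$. This function is homogeneous of degree
$$E(\mathbf a)=d-\operatorname{wt}\mathbf a.$$
It is translation invariant, because $L_{-1}W\subset C_2(W)$. By (2.3),
$$\phi\mathbf Y\Big(\bigotimes_j(u_j\otimes a_j);z\Big)=\beta_{T(z)}(u;z),\qquad T(z)=\sum_TF_{T^*}(\mathbf a;z)\,T.\tag{5.4}$$
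In the base region put $\|F(\mathbf a;z)\|=\|T(z)\|$. For other real configurations, first reorder the pairs $(a_j,z_j)$.

**Proposition 5.3.** *There are a list $\mathbf a^0$ of $k$ homogeneous vectors and a number $0<\gamma=O(H)$ with the following property. Define*
$$M(\mathbf a)=\sup_{z\ \mathrm{real}}\|F(\mathbf a;z)\|\,(\operatorname{sep}z)^\gamma\Big(\frac2{\operatorname{diam}z}\Big)^{E(\mathbf a)+\gamma}.$$
*Then $M(\mathbf a^0)\ge d^{-Cd}$. Every list $\mathbf a$ obtained from $\mathbf a^0$ by adjoining at most $k$ auxiliary lists satisfies*
$$E(\mathbf a)=d+O(H),\qquad M(\mathbf a)\le d^{Cd}.$$

*Proof.* Put $s_j=1-j/k$ for $1\le j\le k$, and extend this sequence periodically. Let
$$f_m(t)=\prod_{j=1}^m(t-s_j)^{-1}.$$
Write $x_0=g^1_{(-m_1)}\cdots g^r_{(-m_r)}\mathbf 1$, and set
$$\tilde x=g^1[f_{m_1}]\cdots g^r[f_{m_r}]\,\mathbf 1^{\otimes k}.$$
At infinity, $f_m=t^{-m}+O(t^{-m-1})$. By (2.1), $\mathbf Y(\tilde x;s)$ is $x_0$ plus terms of weight greater than $d$. So $\phi\mathbf Y(\tilde x;s)=1$.

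Expand $\tilde x$ in tensor products of words. The poles of $f_m$ have order at most $\lceil m/k\rceil$. So in each term the heights add up to at most
$$\sum_i(\operatorname{wt}g^i+m_i/k)=O(H).$$
Hence there are at most $(CkH)^r$ nonzero terms. By Cauchy's estimate, a letter $g^i_{(l_i)}$ carries a coefficient of absolute value at most $(2k)^{m_i+l_i}$. We have $\sum m_i\le d$, and in a nonzero term $\sum l_i\le\deg x_0$. The total cost is therefore at most $d^{Cd}$.

Apply Lemmas 4.1 and 5.2 in each tensor factor, and select one term. We obtain monomials $u_j$, a list $\mathbf a^0=(a_1,\dots,a_k)$, and numbers $h_j\ge2$ with $\sum h_j=O(H)$, such that
$$\Big|\phi\mathbf Y\Big(\bigotimes_j(u_j\otimes a_j);s\Big)\Big|\ge d^{-Cd}.$$
Moreover, for all base vectors $b$ of the relevant module,
$$|u_j|=O(h_j),\qquad|b\otimes a_j|=O(h_j),\qquad\|b\otimes a_j\|\le d^{Ch_j}.$$
By (5.4), Lemma 4.2 for $U$, and Proposition 4.4, it follows that $\|F(\mathbf a^0;s)\|\ge d^{-Cd}$.

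Now let $\mathbf a$ be an enlarged list. It has $n=O(k)$ entries and $\operatorname{wt}\mathbf a=O(H)$. For base vectors $b_j$, the tensor $\bigotimes_j(b_j\otimes a_j)$ is a combination of cost at most $d^{CH}$ of tensor products of monomials of total level $O(H)$.

Let $z\in[-1,1]^n$. Lemma 4.2 for $V$ and Lemma 5.1 bound the left side of (5.4) on this tensor by
$$d^{CH}\big(d^C/\delta(z)\big)^{CH}d^{CkH}.$$
Since $kH=d$, Proposition 4.4 gives
$$\|F(\mathbf a;z)\|\le d^{Cd}\delta(z)^{-\gamma},$$
with one $\gamma=O(H)$ for all these lists.

The expression defining $M$ is invariant under translations and positive dilations. So we may take the extreme points of $z$ to be $\pm1$, and then $\delta(z)=\operatorname{sep}z$. This proves the upper bound. Evaluating at $s$ proves the lower bound. ∎

## 6. The gain inequality

**Proposition 6.1.** *Let $\mathbf a$ be obtained from $\mathbf a^0$ by adjoining fewer than $k$ auxiliary lists, and suppose that $M(\mathbf a)>0$. If $d$ is large, adjoining one suitable auxiliary list gives a list $\mathbf a'$ with*
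$$M(\mathbf a')\ge e^{cd/\sqrt k}M(\mathbf a).$$

We use two classical facts.

**Poisson inequality.** Let $f$ be holomorphic on a half-plane, or on the complement of a segment in the Riemann sphere. Suppose that it extends continuously to the boundary from each side, except at finitely many points where it grows at most like a power. Then
$$\log|f(t_0)|\le\int\log|f|\,d\varpi,$$
where $\varpi$ is harmonic measure seen from $t_0$.

The growth condition holds for each branch of $F_\lambda$ along an affine line of configurations. Indeed, the left side of (5.4) is rational. Apply Lemma 4.3 along segments leading radially away from a collision point, and then apply Proposition 4.4. At infinity, first rescale using homogeneity.

**Propagation of smallness.** Let $\Omega$ be a connected complex manifold, $B$ a nondegenerate compact real box in a coordinate chart, and $K\subset\Omega$ compact. There are a compact set $K'$ and $\theta\in(0,1)$ such that all holomorphic functions $f$ on $\Omega$ satisfy
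$$\sup_K|f|\le\big(\sup_B|f|\big)^\theta\big(\sup_{K'}|f|\big)^{1-\theta}.\tag{6.1}$$
This follows from the two-constants theorem, applied one coordinate at a time and then along chains of polydiscs.

*Proof of Proposition 6.1.* Let $n$ be the length of $\mathbf a$, so that $k\le n\le Ck$. After reordering, choose $z$ in the base region with diameter $2$ and
$$\|F(\mathbf a;z)\|\ge\tfrac12M(\mathbf a)\,\epsilon^{-\gamma},\qquad\epsilon=\operatorname{sep}z\le1.$$
Put $\rho=1/(2n)$. The middle half of $[z_n,z_1]$ contains a gap of length $2\rho$. After a translation we may therefore assume that
$$|z_j|\ge\rho\ \text{ for all }j,\qquad z_1,\,-z_n\in[\tfrac12,\tfrac32].$$

Use $O(n)$ associativity moves to group the positive points and the negative points. We find tree channels $\lambda_+,\lambda_-,\iota$ such that $\lambda=(\lambda_+\boxtimes\lambda_-)\iota$ satisfies
$$|F_\lambda(\mathbf a;z)|\ge C^{-n}M(\mathbf a)\,\epsilon^{-\gamma}.\tag{6.2}$$
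In particular, $\iota:U\to P\boxtimes Q$ is not null. Let $\Delta,\mathbf p,y^0$ be its data from Lemma 3.1. Let $\mathbf a'$ be $\mathbf a$ with $\mathbf p$ adjoined, and put
$$\Theta=M(\mathbf a')\,\epsilon^{-\gamma}.$$

Let $\Omega$ be the universal cover of the space of $r$ distinct ordered points in the disc $|y|<\frac12$. For a channel $\xi:U\to P\boxtimes\dots\boxtimes Q$ with $r$ middle factors, define a holomorphic function on $\Omega$ by
$$G_\xi(y)=F_{(\lambda_+\boxtimes1\boxtimes\lambda_-)\xi}(\mathbf a_+,\mathbf p,\mathbf a_-;\,z_+,\rho y,z_-).$$
We also allow rearrangements of $\mathbf p$. Only finitely many fixed channels $\xi$ will occur.

Suppose that we continue this correlation function from the base region to a real configuration $x$, along a polygonal path with $O(1)$ segments. The resulting braid has $O(k^2)$ crossings. So the value $F$ at the end of the path satisfies
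$$\log|F|\le\log M(\mathbf a')+O(k^2)+\gamma\log\frac1{\operatorname{sep}x}+E'\log\frac{\operatorname{diam}x}2,\tag{6.3}$$
where $E'=E(\mathbf a')+\gamma\in[d/2,2d]$.

**Step 1: a general bound.** We show that on each fixed compact set $K\subset\Omega$,
$$|G_\xi|\le\Theta\,e^{O(H\log k)}.\tag{6.4}$$

Every $y\in K$ is reached from the base region by a polygonal path with $O(1)$ segments. Move the auxiliary points to
$$\rho(\operatorname{Re}y+\tau\operatorname{Im}y),\qquad\operatorname{Im}\tau>0.$$
No collisions occur. The value $\tau=i$ gives the original configuration, and real $\tau$ give real configurations. We apply the Poisson inequality and (6.3), with $d\varpi=d\tau/(\pi(1+\tau^2))$.

The diameter is at most $2+\rho|\tau|$. Its contribution is therefore
$$O\big(d\rho\log(1/\rho)\big)=O(H\log k).$$

Each difference of two points has the form $\alpha+\alpha'\tau$, with $\alpha,\alpha'$ real and $|\alpha+i\alpha'|\ge c\rho\epsilon$. Substituting $\tau=\tan\vartheta$ shows that the set where $|\alpha+\alpha'\tau|<\eta|\alpha+i\alpha'|$ has measure $O(\eta)$. There are $O(k^2)$ pairs of points, so
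$$\int\log\frac1{\operatorname{sep}}\,d\varpi\le\log\frac1\epsilon+O(\log k).\tag{6.5}$$
Since $\gamma=O(H)$, this proves (6.4).

**Step 2: a better bound for split channels.** Let $\xi=\iota\boxtimes\Delta'$, and let $y$ lie in a fixed compact real box in the base region.

The full channel is now a tensor product of two channels out of $U$. The first contains $\mathbf a_+$ and the first auxiliary vector. The second contains all the other vectors. Let $w,w'\in\overline W$ be the values of $\mathbf F$ on these two groups.

Translate the first group by $t$ and call the resulting function $f(t)$, so that $f(0)=G_\xi(y)$. All collisions occur on the segment
$$\Gamma=[-2,-\rho'],\qquad\rho'=\rho(y_1-y_2)\in[c\rho,\rho].$$
For large $t$, homogeneity and (B3) give
$$f(t)=\sum_{h,h'}\phi\big((w_h)_{(h+h'-d-1)}w'_{h'}\big)\,t^{d-h-h'}.$$
Because $\phi$ kills $C_2(W)$, all terms with a positive power of $t$ vanish. Hence $f$ is single-valued and holomorphic on the complement of $\Gamma$ in the Riemann sphere.

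Harmonic measure on $\Gamma$ seen from $0$, with both sides added together, is
$$d\varpi=\frac{\sqrt{2\rho'}\;dt}{\pi|t|\sqrt{(t+2)(-t-\rho')}}.$$
The boundary values of $f$ satisfy (6.3).

For $t\in\Gamma$, the convex hulls of the two groups meet, so the diameter is at most $2$. For $t\in[-\frac32,-\frac12]$, the diameter is at most $\frac32+2\rho\le\frac74$. This interval has measure at least $c\sqrt\rho$. Therefore the diameter contributes at most $-cd/\sqrt k$.

Let $\Sigma$ be the set of the $O(k^2)$ collision values of $t$. The separation is at least $c\rho\epsilon\min(1,\operatorname{dist}(t,\Sigma))$. The formula for $\varpi$ gives
$$\varpi\{\operatorname{dist}(t,\Sigma)<\eta\}\le Ck^2\sqrt{\eta/\rho}.$$
So (6.5) holds here as well.

Since $H\log k=o(d/\sqrt k)$, the Poisson inequality yields
$$|G_\xi|\le\Theta\,e^{-cd/\sqrt k}\tag{6.6}$$
on our box. By (6.1) and (6.4), the bound (6.6) holds on every fixed compact subset of $\Omega$, with a smaller $c$.

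Braiding the middle factors of $\xi$ only rearranges $\mathbf p$ and composes $G_\xi$ with a fixed automorphism of $\Omega$. So (6.6) holds on fixed compact sets for all the split channels in Lemma 3.1(b).

**Step 3: removing the auxiliary points.** Null channels contribute zero. Hence (6.6) holds for $\xi_0=(1\boxtimes\Delta\boxtimes1)\iota$.

By (B3) and Lemma 3.1(a), the function
$$q\longmapsto(\rho q)^{\operatorname{wt}\mathbf p}\,G_{\xi_0}(qy^0)$$
is holomorphic on $|q|\le1$, and its value at $0$ is $F_\lambda(\mathbf a;z)$. Apply (6.6) on the fixed compact path $\{e^{i\vartheta}y^0:0\le\vartheta\le2\pi\}$. The maximum principle gives
$$|F_\lambda(\mathbf a;z)|\le k^CM(\mathbf a')\,\epsilon^{-\gamma}e^{-cd/\sqrt k}.$$
Compare this with (6.2). The factors $\epsilon^{-\gamma}$ cancel, and the proposition follows. ∎

**Proof of Theorem C(a).** Apply Proposition 6.1 $k$ times, starting from $\mathbf a^0$. Proposition 5.3 gives
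$$d^{-Cd}\,e^{cd\sqrt k}\le d^{Cd}.$$
Since $\sqrt k\ge(\log d)^{3/2}$, this fails for large $d$. Thus $W_d\subset C_2(W)$ for all large $d$, and $W$ is $C_2$-cofinite. ∎

## 7. Rationality

If $U$ and $V$ are strongly rational and $U=\operatorname{Com}(W,V)$, then Theorem C(a) and [M1, Main Theorem 5] already show that $W$ is strongly rational. For the general statement we use two recent results.

* The grading-restricted generalized modules of a simple, self-contragredient, $C_2$-cofinite VOA of CFT type form a finite ribbon category [M2].
* A simple algebra in a finite tensor category is exact [CST]. Consequently, the modules over a simple commutative algebra in a finite braided tensor category form a finite tensor category [CMSY].

As in [CM, M1], we show that the unit object is projective by inducing to $V$.

**Proof of Theorem C(b).** The VOA $W$ is simple, of CFT type and $C_2$-cofinite. It is self-contragredient because $L_1W_1\subset L_1V_1=0$. So its module category $\mathcal D$ is a finite ribbon category.

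The Deligne product $\mathcal E=\mathcal C\boxtimes\mathcal D$ is a vertex tensor category of $U\otimes W$-modules [CKM2, Theorem 5.5]. In it, $V$ is a simple commutative algebra, and its local modules are the $V$-modules lying in $\mathcal E$ [HKL, CKM1]. The category $\mathcal E_V$ of all its modules is a finite tensor category.

Let $\operatorname{Ind}:\mathcal E\to\mathcal E_V$ be induction. Since $W_0=W$, Frobenius reciprocity shows that $\operatorname{Ind}$ is fully faithful on $\mathcal D$.

Let $\mathcal C'$ and $\mathcal D'$ be the tensor subcategories of $\mathcal E_V$ formed by the subquotients of objects induced from $\mathcal C$ and $\mathcal D$ respectively. Surjective tensor functors between finite tensor categories preserve projective objects [EGNO, Theorem 6.1.16]. This has two consequences.

First, the unit of $\mathcal C'$ is projective, so $\mathcal C'$ is semisimple.

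Second, $\operatorname{Ind}:\mathcal D\to\mathcal D'$ is an equivalence. Indeed, each projective object of $\mathcal D'$ is also injective, so it is a summand of an induced projective object. By full faithfulness it is itself induced. Every object of $\mathcal D'$ is a cokernel of a map between projective objects, so it is induced too.

It follows that
$$\mathcal D_0=\{X\in\mathcal D:\operatorname{Ind}X\in\mathcal C'\}$$
is a fusion subcategory of $\mathcal D$. We claim that it contains each $W_i$. There is an isomorphism, natural in $X$,
$$\operatorname{Hom}_{\mathcal D}(X,W_i)\cong\operatorname{Hom}_{\mathcal E}(U_i\otimes X,V)\cong\operatorname{Hom}_{\mathcal E_V}(\operatorname{Ind}X,\operatorname{Ind}U_i^*).$$
The identity of $W_i$ gives a map $\operatorname{Ind}W_i\to\operatorname{Ind}U_i^*$. Its kernel is induced from a subobject $X\subset W_i$. The inclusion of $X$ corresponds to zero under the isomorphism, so $X=0$. This proves the claim.

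Let $\Pi$ be the projective cover of the unit $W$ in $\mathcal D$. Encircling $\Pi$ by an object of $\mathcal D_0$ defines an algebra homomorphism
$$K_0(\mathcal D_0)\otimes\mathbb C\to\operatorname{End}\Pi.$$
The source is a product of copies of $\mathbb C$ and the target is local. So each $X\in\mathcal D_0$ acts by a scalar. Naturality with respect to $\Pi\to W$ shows that this scalar is $\dim X$.

In particular, the Kirby colour $\sum_{X\text{ simple}}(\dim X)X$ of $\mathcal D_0$ acts by $\sum(\dim X)^2\ne0$. Strands coloured by objects of $\mathcal D_0$ slide over a loop with this colour. Hence $\Pi$ has trivial monodromy with every object of $\mathcal D_0$, and in particular with every $W_i$.

Thus $\operatorname{Ind}\Pi$ is local, and so it is semisimple by hypothesis. It is also indecomposable, hence simple. Therefore $\Pi=W$, and $\mathcal D$ is semisimple. For a $C_2$-cofinite VOA of CFT type, this is equivalent to rationality; see [M1]. ∎

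**Proof of Theorem A.** A strongly rational $U$ is strongly finitely generated and has a finite-dimensional Zhu algebra. This gives (H1).

It is regular, and its finitely many simple modules are $C_1$-cofinite [ABD] with rational conformal weights [DLM]. Its module category is a rigid vertex tensor category [H2]. This gives (H2).

Condition (H3) holds because $V$ is $C_2$-cofinite. If $V$ is strongly rational, the additional hypotheses of Theorem C(b) hold as well. ∎

**Proof of Theorem B.** Let $V=L_\kappa(\mathfrak g)\otimes L_\ell(\mathfrak g)$. The level $\kappa+\ell$ is admissible. Under the diagonal action, $V$ is a direct sum of admissible modules [KW]. So the diagonal subalgebra is $U=L_{\kappa+\ell}(\mathfrak g)$.

The associated variety of $U$ lies in the nilpotent cone [A1]. Hence the $\mathfrak g$-invariants of $U/C_2(U)$ are finite-dimensional, and so are those of the Zhu algebra. The latter contain $[\omega^U]$, which gives (H1).

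At an admissible level, the grading-restricted generalized modules form a semisimple vertex tensor category with finitely many simple objects [A2, CHY]. This category is rigid by [EP]. Its simple objects are quotients of Weyl modules, so they are $C_1$-cofinite with rational conformal weights. This gives (H2). Since $V$ is self-contragredient and $L_\ell(\mathfrak g)$ is regular, it also gives the hypotheses of Theorem C(b).

Finally, the quotient in (H3) is a commutative algebra in which $x\otimes1=-1\otimes x$ for $x\in\mathfrak g$. It is therefore a quotient of $L_\ell(\mathfrak g)/C_2(L_\ell(\mathfrak g))$, which is finite-dimensional. Theorem C applies. ∎
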